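\documentclass[10pt,a4paper]{article}
\usepackage{a4,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof }}{\hfill$\Box$\medskip}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\skw}{skew}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Cic}{\mathring{\mathsf C}^{\infty}}
\newcommand{\Wc}{\mathring{\mathsf W}^{p}(\Curl;\om)}
\newcommand{\Hc}{\mathring{\mathsf H}(\Curl;\om)}

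\title{\sc The Optimal Korn Constant for Incompatible Tensor Fields\\
in all $\mathsf L^p$-Spaces and all Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal Korn constant in the inequality of Neff, Pauly and Witsch.
Let $N\ge2$, $1<p<\infty$ and $p^*:=\max\{p,p/(p-1)\}$, and let $\om\subset\R^N$ be any
nonempty open set contained in a slab of width $w$. We show that tensor fields $P$ with
vanishing tangential trace satisfy
\begin{align}
\norm{P-\dev\sym P}_p&\le(p^*-1)\norm{\dev\sym P}_p+\kappa_pw\norm{\Curl P}_p,\label{A}\\
\norm{P}_p&\le K_p\norm{\dev\sym P}_p+\kappa_pw\norm{\Curl P}_p,\label{B}
\end{align}
with explicit constants $K_p$, $\kappa_p$ depending on $p$ alone.
The constants $p^*-1$ and $K_p$ are optimal for every $p$, $N$ and $\om$, and they remain so
with $\sym$ in place of $\dev\sym$. For $p=2$ the constant $\kappa_2=\sqrt2/\pi$ is optimal as well.
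For compatible fields $P=\na u$ we obtain that the best constant in Korn's first inequality
$$\norm{\skw\na u}_p\le C\norm{\sym\na u}_p$$
is $p^*-1$ in every dimension, as conjectured by Cassese.
For skew-symmetric fields and $p=2$ we obtain Poincar\'e's estimate with the sharp constant of the slab.
\end{abstract}

\section{Introduction: Coercivity in Gradient Plasticity}

In infinitesimal gradient plasticity with plastic spin, the plastic distortion $P$ need not be
symmetric and need not be a gradient. The defect and hardening parts of the energy,
$$\int_\om\mu|\sym P|^2+\frac\mu2L_c^2|\Curl P|^2,$$
contain no term in $\skw P$. Neff, Pauly and Witsch \cite{NPW} showed that they are nevertheless
coercive: for $p=2$ and a bounded domain $\om\subset\R^3$ with connected Lipschitz boundary there
is $c>0$ with
\begin{equation}\label{npw}
c\norm{P}_p\le\norm{\sym P}_p+\norm{\Curl P}_p
\end{equation}
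for all $P$ with vanishing tangential trace. Their proof gives
\begin{equation}\label{chat}
\norm{P}_2\le\hat c\,\big(\norm{\sym P}_2^2+\norm{\Curl P}_2^2\big)^{1/2}
\end{equation}
with $\hat c=\max\{2,\sqrt5c_m\}$, where $c_m$ is the Maxwell constant of $\om$.

The estimate has since been extended to mixed boundary conditions and higher dimensions
\cite{NPW2,NPW3}, to $1<p<\infty$ \cite{LN}, and to trace-free strains and weaker dislocation
energies \cite{LN2,LMN}. Scale invariant versions, including the case $\Curl P\in\mathsf L^1$,
are given in \cite{GLP,CG,GS,GLN,GLV}. These works do not identify the optimal constants.
For $p\ne2$ and $N\ge3$ the optimal constant was, to our knowledge, unknown even for gradients.
The closest result is due to Cassese \cite{Cas}. He placed the best constant in
$\norm{\skw\na u}_p\le C\norm{\sym\na u}_p$, and in its trace-free variant, between $p^*-1$ and
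$\sqrt3(p^*-1)$, and conjectured that the lower bound is the true value.
For $N=2$ this follows from the recent proof of Iwaniec's conjecture on the Beurling--Ahlfors
transform by Agazzi et al.\ \cite{Iw}.

We prove Cassese's conjecture in all dimensions, as the compatible case of \eqref{A}.
The estimates \eqref{A} and \eqref{B} require neither regularity nor boundedness of $\om$, and no
topological condition. They give the exact best constant in \eqref{npw} for all $p$, all $N$ and
all open sets of width at most $\sqrt2$. For $p=2$ the width may be as large as $\pi$, and we also
obtain the best $\hat c$ in \eqref{chat} as a function of the width.
Two questions remain open: the optimal coefficient of $\Curl P$ for $p\ne2$, and the best constant
in \eqref{npw} for an individual set of large width. We answer the second one for $p=2$ and convex
planar domains.

The strategy for the upper bounds is taken from \cite{Iw}. There, the integrand of Burkholder
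\cite{Bur} and \v Sver\'ak \cite{Sv} is estimated from below by means of a truncation, and the
error term is shown to have a sign by a translation argument. The truncation in \cite{Iw} is the
projection of one scalar component onto Lipschitz functions, and it is combined with the planar
determinant. We truncate the whole strain instead, by a vector valued obstacle problem.
This is a variant of partial balayage \cite{GSa}; an obstacle decomposition has also been used
for weak type bounds of Riesz transforms \cite{OSS}. The outcome is a bound for all matrices of
second order Riesz transforms. An extension of \cite{Iw} to differential forms is announced there,
and may overlap with this intermediate step. The martingale analogue of $K_p$ was studied in
\cite{BJV,Iv}. Our lower bounds use the staircase construction familiar from \cite{CFM,Cas}.

Section \ref{prelim} fixes the notation and provides the tools.
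Section \ref{main} contains the estimates and the proof of their optimality.
Section \ref{twodim} treats convex domains in the plane.

\section{Definitions and Preliminaries}\label{prelim}

Throughout, $N\ge2$ and $1<p<\infty$. Vectors and matrices carry the Euclidean norm, and
$\norm{\,\cdot\,}_p$ is the corresponding $\mathsf L^p$-norm. For $t\ge0$ let
$$F(t):=(1+t^2)^{p/2}-1,\qquad G(t):=1+\big((p-1)t-1\big)(1+t)^{p-1}.$$
Then $G(0)=0$ and $G'(t)=p(p-1)t(1+t)^{p-2}$. With $z:=1/(p-1)$ we have $G(z)=1$.
Our constants are
\begin{equation}\label{const}
K_p:=\begin{cases}\sqrt{1+(p-1)^2},&p\ge2,\\[1mm]
\Big(1+\sup\limits_{t\ge z}\dfrac{F(t)}{G(t)}\Big)^{1/p},&p<2,\end{cases}
\qquad
\kappa_p:=\begin{cases}\sqrt2/\pi,&p=2,\\[1mm](p^*-1)/\sqrt2,&p\ne2.\end{cases}
\end{equation}
The choice $t=z$ shows that $K_p\ge\sqrt{1+(p^*-1)^2}$ for all $p$.

\subsection{Functions and Vector Fields}

For $L,w>0$ we consider the torus $\TT:=(\R/2L\Z)^{N-1}\times(\R/2w\Z)$.
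A field $f$ on $\TT$ is called {\it antiperiodic} if $f(x+we_N)=-f(x)$. Such a field has mean zero.
If it is smooth, then
\begin{equation}\label{wirt}
\norm{f}_p\le\frac w2\norm{\p_Nf}_p,\qquad\norm{f}_2\le\frac w\pi\norm{\p_Nf}_2.
\end{equation}
The first estimate follows from $f(x)=\frac12\int_0^w\p_Nf(x-se_N)\,ds$. The second holds because
all frequencies $\xi$ of $f$ satisfy $|\xi_N|\ge\pi/w$.

Let $V,V'$ be finite dimensional Euclidean spaces. A symbol
$M(\xi)=\sum_{j,k}\xi_j\xi_kM_{jk}$ with linear maps $M_{jk}:V\to V'$ is called {\it admissible} if
$$|M(\xi)a|\le|\xi|^2|a|\qquad\forall\,\xi\in\R^N,\ a\in V.$$
On fields in $\mathsf L^2(\TT,V)$ of mean zero it defines the operator $T:=M(\p)\Delta^{-1}$.
By Parseval's identity, $\norm{Tf}_2\le\norm{f}_2$. The operator $T$ preserves smoothness and
antiperiodicity, and its adjoint belongs to the admissible symbol $M(\xi)^T$.

\begin{lem}\label{obstacle}
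{\sf(Obstacle Decomposition)}
Let $f\in\mathsf L^2(\TT,V)$ have mean zero and let $t>0$. There is $v\in\mathsf H^2(\TT,V)$ such
that $g:=f+\Delta v$ satisfies
$$|g|\le t\quad\text{and}\quad g\cdot v=t|v|\quad\text{a.e.},\qquad\int_\TT g\cdot\Delta v\le0.$$
\end{lem}

\begin{proof}
The functional
$$J(v):=\int_\TT\frac12|\na v|^2+t|v|-f\cdot v$$
is convex and continuous on $\mathsf H^1(\TT,V)$. It is coercive, since Poincar\'e's estimate gives
$|\int f\cdot v|\le C\norm{f}_2\norm{\na v}_2$ and $\norm{v}_2\le C(\norm{\na v}_2+\norm{v}_1)$.
Let $v$ be a minimizer and let $g:=f+\Delta v\in\mathsf H^{-1}$.

Comparing $v$ with $v+\eps\varphi$ and letting $\eps\downarrow0$, we get
$\langle g,\varphi\rangle\le t\norm{\varphi}_1$ for all $\varphi\in\mathsf H^1$.
Hence $g\in\mathsf L^\infty$ and $|g|\le t$. In particular $\Delta v\in\mathsf L^2$, so that
$v\in\mathsf H^2$. Comparing $v$ with $(1-\eps)v$ gives $\int g\cdot v\ge t\norm{v}_1$, and thus
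$g\cdot v=t|v|$ a.e. Consequently, for all $h\in\R$ and $k=1,\dots,N$,
$$\int_\TT g\cdot\big(v(\cdot+he_k)+v(\cdot-he_k)-2v\big)
\le t\norm{v}_1+t\norm{v}_1-2t\norm{v}_1=0.$$
We divide by $h^2$, let $h\to0$ and sum over $k$ to obtain the last assertion.
\end{proof}

\begin{lem}\label{burk}
{\sf(Burkholder-Type Estimate)}
Let $1<p<2$ and let $M$ be admissible. For all $f\in\mathsf L^2(\TT,V)$ of mean zero
$$\int_\TT\big((p-1)|Tf|-|f|\big)\big(|f|+|Tf|\big)^{p-1}\le0.$$
\end{lem}

\begin{proof}
For $t>0$ and $x,y\ge0$ we use the Burkholder--\v Sver\'ak function
$$L_t(x,y):=\begin{cases}x^2-y^2,&x+y\le t,\\2tx-t^2,&x+y>t.\end{cases}$$
The identity $(x^2-y^2)-(2tx-t^2)=(t-x-y)(t-x+y)$ shows that
\begin{equation}\label{Lt}
L_t(x,y)\ge2tx-t^2\quad\text{always},\qquad L_t(x,y)\ge x^2-y^2\quad\text{if }x\le t.
\end{equation}
Let $v,g$ be as in Lemma \ref{obstacle}. Then $f=g-\Delta v$ and $Tf=Tg-M(\p)v$. We claim that
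\begin{equation}\label{point}
L_t(|f|,|Tf|)\ge|g|^2-|Tg|^2-2g\cdot\Delta v\quad\text{a.e.}
\end{equation}
The gradient of a Sobolev function vanishes a.e.\ on its zero set \cite[Lemma 7.7]{GT}.
Applying this twice, we see that $\na^2v=0$ a.e.\ on $\{v=0\}$. On this set we therefore have
$f=g$, $Tf=Tg$ and $|f|\le t$, and \eqref{point} follows from the second inequality in \eqref{Lt}.
On $\{v\ne0\}$ we have $|g|=t$, and the first inequality in \eqref{Lt} gives
$$L_t(|f|,|Tf|)\ge2g\cdot f-|g|^2=|g|^2-2g\cdot\Delta v.$$
This proves \eqref{point}. Since $\norm{Tg}_2\le\norm{g}_2$ and $\int g\cdot\Delta v\le0$, we conclude
\begin{equation}\label{Lpos}
\int_\TT L_t(|f|,|Tf|)\ge0\qquad\forall\,t>0.
\end{equation}
Finally, as in \cite{Bur,BM}, we integrate over $t$. With $\sigma:=x+y>0$,
\begin{align*}
\int_0^\infty t^{p-3}L_t(x,y)\,dt
&=\frac{2x\sigma^{p-1}}{p-1}-\frac{\sigma^p}p+\frac{(x-y)\sigma^{p-1}}{2-p}
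=\frac{2\big(x-(p-1)y\big)\sigma^{p-1}}{p(p-1)(2-p)}.
\end{align*}
The integral of $t^{p-3}|L_t(x,y)|$ is at most $C\sigma^p$. Hence Fubini's theorem and
\eqref{Lpos} yield the assertion.
\end{proof}

\begin{lem}\label{riesz}
{\sf(Second Order Riesz Transforms)}
Let $M$ be admissible. For all $1<p<\infty$ and all smooth antiperiodic $f$
$$\norm{Tf}_p\le(p^*-1)\norm{f}_p,\qquad
\big\|(|f|^2+|Tf|^2)^{1/2}\big\|_p\le K_p\norm{f}_p.$$
\end{lem}

\begin{proof}
The case $p=2$ is clear. Let $p<2$, so that $z=p^*-1>1$. In this case we only use that
$f\in\mathsf L^2$ has mean zero. Let $H(t)$ be $t^p$ or $(1+t^2)^{p/2}$, and suppose that
\begin{equation}\label{major}
H(t)\le a+\gamma\big(G(t)-1\big)\qquad\forall\,t\ge0
\end{equation}
with some $\gamma\ge0$. We put $t=y/x$ and multiply by $x^p$. The last term becomes
$\gamma((p-1)y-x)(x+y)^{p-1}$, and the resulting inequality extends to $x=0$ by continuity.
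By Lemma \ref{burk}, the integral of $|Tf|^p$, respectively of $(|f|^2+|Tf|^2)^{p/2}$, is then at
most $a\norm{f}_p^p$.

For $H(t)=t^p$ the quotient $H'/G'=z(1+1/t)^{2-p}$ is decreasing. With $\gamma:=H'(z)/G'(z)$ the
function $H-\gamma G$ is therefore maximal at $z$. This is \eqref{major} with $a=z^p$.

For $H=1+F$ we consider
$$\rho(t):=\frac{F'(t)}{G'(t)}=z\Big(\frac{(1+t)^2}{1+t^2}\Big)^{1-p/2}.$$
This function increases strictly on $(0,1)$, satisfies $\rho(t)=\rho(1/t)$, and tends to $z$ at
$0$ and $\infty$. Hence $F/G$ exceeds $z$ on $(0,\infty)$ and tends to $z$ at both ends.
It attains its maximum $\gamma_0$ at some $t_0$, where $\rho(t_0)=\gamma_0$.
Since $F/G<\rho$ on $(0,1]$, we have $t_0>1$.

If $t_0\ge z$, then $\gamma_0=K_p^p-1$, and $F\le\gamma_0G$ is \eqref{major} with $a=K_p^p$.
If $t_0<z$, let $\gamma:=\rho(z)<\gamma_0$. The function $\Psi:=F-\gamma G$ decreases on
$(0,1/z)$, increases on $(1/z,z)$ and decreases on $(z,\infty)$. Moreover,
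$$\Psi(z)\ge\Psi(t_0)=(\gamma_0-\gamma)G(t_0)>0=\Psi(0).$$
Thus $\Psi\le\Psi(z)$, which is \eqref{major} with $a=1+F(z)\le K_p^p$.

Now let $p>2$ and $p':=p/(p-1)$. The field $h:=|Tf|^{p-2}Tf$ is continuous and antiperiodic, so it
has mean zero. The first part of the proof, applied to $T^*$ and $p'$, gives
$$\norm{Tf}_p^p=\int_\TT f\cdot T^*h\le(p-1)\norm{f}_p\norm{h}_{p'}
=(p-1)\norm{f}_p\norm{Tf}_p^{p-1}.$$
This is the first estimate. The second follows by the triangle inequality in $\mathsf L^{p/2}$.
\end{proof}

\subsection{Tensor Fields}

For $X\in\R^{N\times N}$ we write $\sym X:=(X+X^T)/2$, $\skw X:=X-\sym X$ and
$\dev X:=X-(\tr X/N)\id$. For a tensor field $P$ we set $(\Div P)_i:=\sum_j\p_jP_{ij}$ and
$$(\Curl P)_{ijk}:=\p_jP_{ik}-\p_kP_{ij},\qquad
|\Curl P|^2:=\sum_i\sum_{j<k}(\Curl P)_{ijk}^2.$$
For $N=3$ this is the row-wise rotation with its usual norm.
For an open set $\om$, the space $\Wc$ is the completion of the test fields $\Cic(\om)$ in the norm
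$\norm{P}_p+\norm{\Curl P}_p$. For $p=2$ it is the space $\Hc$ of \cite{NPW}.

The following lemma is a second order form of the classical Nye identity.

\begin{lem}\label{nye}
{\sf(Representation of the Skew and Spherical Parts)}
There are an admissible symbol $M$, acting on symmetric trace-free matrices, and a symbol $B$,
linear in $\xi$ and with $|B(\xi)\alpha|\le\sqrt2\,|\xi|\,|\alpha|$, such that for all smooth $P$
\begin{equation}\label{rep}
\Delta(P-\dev\sym P)=M(\p)\dev\sym P+B(\p)\Curl P.
\end{equation}
The values of $M(\xi)$ are orthogonal to all symmetric trace-free matrices.
\end{lem}

\begin{proof}
Let $S:=\sym P$, $A:=\skw P$, $E:=\dev S$ and $\alpha:=\Curl P$. We put
$$\beta_{ijk}:=\tfrac12(\alpha_{ikj}+\alpha_{jik}+\alpha_{kij}),\qquad a_j:=\sum_k\alpha_{kkj}.$$
Inserting the definitions gives $\p_kA_{ij}=\p_jS_{ik}-\p_iS_{jk}+\beta_{ijk}$.
We apply $\p_k$ and sum over $k$. The contributions of $\tr P$ cancel, and we get
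$$\Delta A_{ij}=\p_j(\Div E)_i-\p_i(\Div E)_j+\sum_k\p_k\beta_{ijk}.$$
Furthermore, $\dv a=\dv\Div E-\frac{N-1}N\Delta\tr P$. Hence \eqref{rep} holds with
$$M(\xi)E:=E\xi\otimes\xi-\xi\otimes E\xi+\frac{\xi\cdot E\xi}{N-1}\id,\qquad
\big(B(\xi)\alpha\big)_{ij}:=\sum_k\xi_k\beta_{ijk}-\frac{\xi\cdot a}{N-1}\delta_{ij}.$$
Both expressions are covariant under rotations, so it suffices to estimate them for $\xi=e_N$.
Since $\tr E=0$, we have $\sum_{i<N}E_{ii}^2\ge E_{NN}^2/(N-1)$. Therefore
$$|M(e_N)E|^2=2\sum_{i<N}E_{iN}^2+\frac N{(N-1)^2}E_{NN}^2
\le2\sum_{i<N}E_{iN}^2+\frac N{N-1}E_{NN}^2\le|E|^2.$$
Next, $\beta_{ijN}$ is skew-symmetric in $i,j$, and $\beta_{iNN}=\alpha_{NiN}$.
The Cauchy--Schwarz inequality gives
$$|B(e_N)\alpha|^2\le2\sum_{i<N}\alpha_{NiN}^2
+\frac32\sum_{i<j<N}\big(\alpha_{ijN}^2+\alpha_{jiN}^2+\alpha_{Nij}^2\big)
+\frac N{N-1}\sum_{k<N}\alpha_{kkN}^2.$$
No component of $\alpha$ occurs twice, so the right hand side is at most $2|\alpha|^2$.
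\end{proof}

For the lower bounds we need a standard fact, see \cite[Theorem 6.9]{Dac} and
\cite[Appendix]{KP}.

\begin{lem}\label{envelope}
{\sf(Quasiconvex Envelope)}
Let $W:\R^{N\times N}\to\R$ be continuous, let $\mathbb B$ be the unit ball, and let
$$\widehat W(X):=\inf_{u\in\Cic(\mathbb B,\R^N)}\frac1{|\mathbb B|}\int_{\mathbb B}W(X+\na u).$$
Then either $\widehat W\equiv-\infty$, or $\widehat W$ is real valued and convex along every line
whose direction has rank one.
\end{lem}

\section{Main Results}\label{main}

We say that $\om$ has {\it width at most $w$} if it lies between two parallel hyperplanes at
distance $w$.

\begin{lem}\label{upper}
Let $\om\subset\R^N$ be open and of width at most $w$. Then \eqref{A} and \eqref{B} hold for all
$P\in\Wc$.
\end{lem}

\begin{proof}
By density we may assume $P\in\Cic(\om)$. After a rigid change of coordinates, $P$ is supported in
$(-L,L)^{N-1}\times(0,w)$ for some $L$. We extend it to a smooth antiperiodic field on $\TT$.
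This multiplies all norms in \eqref{A} and \eqref{B} by $2^{1/p}$.

Let $E:=\dev\sym P$, and let $T$ belong to the symbol $M$ of Lemma \ref{nye}.
All fields involved have mean zero, so \eqref{rep} gives
$$P=E+TE+R,\qquad R:=B(\p)\Delta^{-1}\Curl P.$$
The symbol $\xi_NB(\xi)/\sqrt2$ is admissible. By Lemma \ref{riesz},
$$\norm{\p_NR}_p\le\sqrt2\,(p^*-1)\norm{\Curl P}_p.$$
Since $R$ is antiperiodic, \eqref{wirt} yields $\norm{R}_p\le\kappa_pw\norm{\Curl P}_p$.
Moreover, $E$ and $TE$ are pointwise orthogonal. Using Lemma \ref{riesz} again, we obtain
$$\norm{TE}_p\le(p^*-1)\norm{E}_p,\qquad\norm{E+TE}_p\le K_p\norm{E}_p.$$
Both assertions now follow from the triangle inequality.
\end{proof}

The first part of the next lemma is known \cite{Cas}. We obtain it along with the second.

\begin{lem}\label{lower}
Let $\om\subset\R^N$ be open and nonempty, and let $C\ge0$.
\begin{itemize}
\item[\rm(i)] If $\norm{\skw\na u}_p\le C\norm{\sym\na u}_p$ for all $u\in\Cic(\om,\R^N)$,
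then $C\ge p^*-1$.
\item[\rm(ii)] If $\norm{\na u}_p\le C\norm{\sym\na u}_p$ for all $u\in\Cic(\om,\R^N)$,
then $C\ge K_p$.
\end{itemize}
\end{lem}

\begin{proof}
Let $W(X):=C^p|\sym X|^p-|\skw X|^p$ in case (i), and $W(X):=C^p|\sym X|^p-|X|^p$ in case (ii).
By translation and scaling the hypothesis holds on $\mathbb B$, so $\widehat W(0)=0$.
By Lemma \ref{envelope}, $\widehat W$ is finite and rank-one convex. Clearly $\widehat W\le W$.
Like $W$, the function $\widehat W$ is even, $p$-homogeneous and invariant under orthogonal
conjugation. We restrict both functions to the matrices
$$X(x,y):=\frac{x+y}{\sqrt2}\,e_1\otimes e_2+\frac{x-y}{\sqrt2}\,e_2\otimes e_1,\qquad
|\sym X|=|x|,\quad|\skw X|=|y|,$$
and write $W(x,y)$ and $U(x,y):=\widehat W(X(x,y))$. Then $U$ is convex in the directions
$(1,\pm1)$. It is even in each variable, since exchanging $e_1$ and $e_2$ changes the sign of $y$.

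Let $0<s<1$, $u_0:=U(1,0)$ and $u_1:=U(1-s,s)$. Convexity in the direction $(1,-1)$ and
homogeneity give
$$U(\sigma-y,y)\le\sigma^pu_0+\sigma^{p-1}\frac ys(u_1-u_0),\qquad0\le y\le s\sigma.$$
By convexity in the direction $(1,1)$ and evenness in $y$, for small $\eps>0$,
\begin{align*}
2u_0&\le U(1+\eps,\eps)+U(1-\eps,\eps)\\
&\le\big((1+2\eps)^p+1\big)u_0+\big((1+2\eps)^{p-1}+1\big)\frac\eps s(u_1-u_0).
\end{align*}
We subtract $2u_0$, divide by $2\eps/s$ and let $\eps\to0$. This gives $(ps-1)u_0+u_1\ge0$.
For $s=t/(1+t)$, after multiplication by $(1+t)^p$, it reads
$$\big(G(t)-1\big)U(1,0)+U(1,t)\ge0.$$
For $t\ge z$ we have $G(t)\ge1$, so $U$ may be replaced by $W$. The same argument applies with
$x$ and $y$ exchanged, and there we take $t=z$. Altogether,
\begin{equation}\label{nec}
\big(G(t)-1\big)W(1,0)+W(1,t)\ge0\quad\forall\,t\ge z,\qquad W(z,1)\ge0.
\end{equation}
In case (i), the first inequality with $t=z$ gives $C\ge1/(p-1)$, and the second gives $C\ge p-1$.
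In case (ii), the first inequality is $G(t)(C^p-1)\ge F(t)$ for $t\ge z$, and the second is
$C^2\ge1+(p-1)^2$.
\end{proof}

We can now state our main result.

\begin{theo}\label{maintheo}
Let $N\ge2$ and $1<p<\infty$, and let $\om\subset\R^N$ be open, nonempty and of width at most $w$.
With the constants \eqref{const}, all $P\in\Wc$ satisfy
\begin{align*}
\norm{\skw P}_p\le\norm{P-\dev\sym P}_p&\le(p^*-1)\norm{\dev\sym P}_p+\kappa_pw\norm{\Curl P}_p,\\
\norm{P}_p&\le K_p\norm{\dev\sym P}_p+\kappa_pw\norm{\Curl P}_p.
\end{align*}
\begin{itemize}
\item[\rm(i)] For no such $\om$ can $p^*-1$ or $K_p$ be decreased, whatever the coefficient of
$\Curl P$. This remains true for the weaker estimates of $\skw P$ and $P$ with $\sym P$ on the right.
\item[\rm(ii)] In the class of rectangular boxes of width $w$, the constant $\kappa_2=\sqrt2/\pi$
cannot be decreased, whatever the coefficient of the strain term.
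\end{itemize}
\end{theo}

\begin{proof}
The estimates are Lemma \ref{upper}, and (i) follows from Lemma \ref{lower} with $P=\na u$.
For (ii), let $\om_L:=(0,L)^{N-1}\times(0,w)$, and let $\varphi_L$ be its first Dirichlet
eigenfunction with $\norm{\varphi_L}_2=1$. Then $\norm{\p_N\varphi_L}_2=\pi/w$ and
$\norm{\p_j\varphi_L}_2=\pi/L$ for $j<N$. For $t\ge1$ the field
$P:=\varphi_L(e_N\otimes e_1-t\,e_1\otimes e_N)$ belongs to $\mathring{\mathsf H}(\Curl;\om_L)$.
It is trace-free and satisfies
\begin{equation}\label{example}
\norm{\sym P}_2=\frac{t-1}{\sqrt2},\qquad\norm{\skw P}_2=\frac{t+1}{\sqrt2},\qquad
\lim_{L\to\infty}\norm{\Curl P}_2=\frac\pi w.
\end{equation}
The choice $t=1$ proves (ii).
\end{proof}

For the original forms \eqref{npw} and \eqref{chat} of the inequality we obtain

\begin{cor}\label{best}
Let $\om$ be as in Theorem \ref{maintheo}.
\begin{itemize}
\item[\rm(i)] The estimate \eqref{npw} holds on $\Wc$ with $c=1/\max\{K_p,\kappa_pw\}$.
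If $w\le\sqrt2$, or if $p=2$ and $w\le\pi$, the best constant in \eqref{npw} is exactly $1/K_p$.
\item[\rm(ii)] With $d:=w/\pi$, the estimate \eqref{chat} holds on $\Hc$ with
$$\hat c^{\,2}=1+d^2+\sqrt{1+d^4}.$$
No smaller constant is valid for all boxes of width $w$.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) follows from Theorem \ref{maintheo}, since $K_p\ge p^*-1$ and $K_2=\sqrt2$.
For (ii), let $s:=\norm{\sym P}_2$ and $r:=\norm{\Curl P}_2$. Theorem \ref{maintheo} gives
$$\norm{P}_2^2\le s^2+(s+\sqrt2\,d\,r)^2.$$
The largest eigenvalue of this quadratic form in $(s,r)$ is $1+d^2+\sqrt{1+d^4}$, and it has an
eigenvector with positive entries. By \eqref{example}, equality is approached for every ratio
$s/r\in[0,\infty)$.
\end{proof}

Test fields have compact support, so for gradients the width plays no role.

\begin{cor}\label{korn}
{\sf(Korn's First Inequality: Optimal Constants)}
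Let $\om\subset\R^N$ be open and nonempty. For all $u\in\mathring{\mathsf W}^{1,p}(\om,\R^N)$
$$\Big\|\skw\na u+\frac{\dv u}N\id\Big\|_p\le(p^*-1)\norm{\dev\sym\na u}_p,\qquad
\norm{\na u}_p\le K_p\norm{\dev\sym\na u}_p.$$
In particular, $\norm{\skw\na u}_p\le(p^*-1)\norm{\sym\na u}_p$ and
$\norm{\na u}_p\le K_p\norm{\sym\na u}_p$. All four constants are optimal.
\end{cor}

\begin{rem}
{\sf(Scale Invariant Variant)}
\rm Some restriction on $\om$ is needed in Theorem \ref{maintheo}. By dilating a skew-symmetric
test field one sees that \eqref{npw} fails if $\om$ contains arbitrarily large balls.
No restriction is needed if $\Curl P$ is measured with the Sobolev exponent $q:=Np/(N+p)$,
where $p>N/(N-1)$. In that case
$$\norm{P}_p\le K_p\norm{\dev\sym P}_p+C(N,p)\norm{\Curl P}_q
\qquad\forall\,P\in\Cic(\R^N),$$
and $K_p$ is optimal by Lemma \ref{lower}. This identifies the best Korn constant in the
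corresponding inequalities of \cite{GS,GLN}.

For the proof, let $u$ be the Newton potential with $\Delta u=\Div P$, and let $Q:=P-\na u$.
Then $\Delta Q_{ik}=\sum_j\p_j(\Curl P)_{ijk}$, and the Hardy--Littlewood--Sobolev inequality gives
$\norm{Q}_p\le C\norm{\Curl P}_q$. Since $u=O(|x|^{1-N})$ and $\na u=O(|x|^{-N})$, a cut-off shows
that Corollary \ref{korn} applies to $u$. Hence
$\norm{P}_p\le K_p\norm{\dev\sym P}_p+(K_p+1)\norm{Q}_p$.
\end{rem}

\section{Two Dimensions: Convex Domains}\label{twodim}

For $N=2$ and $p=2$ we can determine the best constant in \eqref{npw} for convex domains of any size.
Let $\om\subset\R^2$ be bounded and convex, with first Dirichlet eigenvalue $\lambda_1$.
Here $\Curl P$ is the vector field with components $\p_1P_{i2}-\p_2P_{i1}$.
We use the classical fact that for $a\in\mathsf L^2(\om)$ the solution
$\varphi\in\mathring{\mathsf H}^1(\om)$ of $\Delta\varphi=a$ lies in $\mathsf H^2(\om)$ and satisfies
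$\norm{\na^2\varphi}_2\le\norm{a}_2$, see \cite[Sections 3.1, 3.2]{Gri}.

\begin{theo}
All $P\in\Hc$ satisfy
\begin{align*}
\norm{\skw P}_2&\le\norm{\dev\sym P}_2+\sqrt{2/\lambda_1}\,\norm{\Curl P}_2,\\
\norm{P}_2&\le\sqrt2\,\norm{\sym P}_2+\sqrt{2/\lambda_1}\,\norm{\Curl P}_2,
\end{align*}
and each of the four coefficients is optimal. In particular, the best constant in \eqref{npw} is
$c=\min\{1,\sqrt{\lambda_1}\}/\sqrt2$.
\end{theo}

\begin{proof}
Let $P\in\Cic(\om)$ and
$$a:=\tfrac12(P_{12}-P_{21}),\qquad s:=\tfrac12(P_{12}+P_{21}),\qquad d:=\tfrac12(P_{11}-P_{22}).$$
Then $|\skw P|^2=2a^2$ and $|\dev\sym P|^2=2(s^2+d^2)$. With $\varphi$ as above, partial
integration gives
$$\norm{a}_2^2=-\int_\om\Curl P\cdot\na\varphi
-\int_\om\Big(s\,(\p_1^2\varphi-\p_2^2\varphi)-2d\,\p_1\p_2\varphi\Big).$$
We have $\norm{\na\varphi}_2\le\norm{a}_2/\sqrt{\lambda_1}$ and
$$\int_\om(\p_1^2\varphi-\p_2^2\varphi)^2+4(\p_1\p_2\varphi)^2
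=2\norm{\na^2\varphi}_2^2-\norm{a}_2^2\le\norm{a}_2^2.$$
The Cauchy--Schwarz inequality now yields the first estimate. The second follows from it and from
$\norm{P}_2^2=\norm{\sym P}_2^2+\norm{\skw P}_2^2$.

The coefficients of the strain terms are optimal by Lemma \ref{lower}.
If $h$ is the first Dirichlet eigenfunction, the field $P:=h(e_1\otimes e_2-e_2\otimes e_1)$ has
$\sym P=0$ and $\Curl P=\na h$. It gives equality in both estimates.
\end{proof}

For a convex domain in $\R^3$ the natural counterpart would be that the best value of $1/c$ in
\eqref{npw}, for $p=2$, is the larger of $\sqrt2$ and the Poincar\'e constant
$\sup\norm{A}_2/\norm{\Curl A}_2$ over skew-symmetric fields $A\in\Hc$.
By Corollary \ref{best} this is true for width at most $\pi$. We do not know whether it holds
in general.

{\footnotesize
\begin{thebibliography}{99}
\bibitem{Iw} A. Agazzi, K. Astala, R. Ba\~nuelos et al.,
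Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform,
arXiv:2609.28311.
\bibitem{BM} A. Baernstein II, S. Montgomery-Smith,
Some conjectures about integral means of $\p f$ and $\bar\p f$,
in: Complex Analysis and Differential Equations (Uppsala, 1997), 92--109.
\bibitem{BJV} N. Boros, P. Janakiraman, A. Volberg,
Sharp $L^p$-bounds for a perturbation of Burkholder's martingale transform,
C. R. Math. Acad. Sci. Paris 349 (2011).
\bibitem{Bur} D. L. Burkholder,
Differential subordination of harmonic functions and martingales,
Lecture Notes in Math. 1384, Springer, 1989, 1--23.
\bibitem{Cas} G. Cassese,
Korn's inequality from the viewpoint of calculus of variations, arXiv:2603.22431.
\bibitem{CFM} S. Conti, D. Faraco, F. Maggi,
A new approach to counterexamples to $L^1$ estimates,
Arch. Ration. Mech. Anal. 175 (2005).
\bibitem{CG} S. Conti, A. Garroni,
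Sharp rigidity estimates for incompatible fields as a consequence of the Bourgain Brezis div-curl
result, C. R. Math. Acad. Sci. Paris 359 (2021).
\bibitem{Dac} B. Dacorogna, Direct Methods in the Calculus of Variations, 2nd ed., Springer, 2008.
\bibitem{GLP} A. Garroni, G. Leoni, M. Ponsiglione,
Gradient theory for plasticity via homogenization of discrete dislocations,
J. Eur. Math. Soc. 12 (2010).
\bibitem{GT} D. Gilbarg, N. S. Trudinger,
Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.
\bibitem{GLN} F. Gmeineder, P. Lewintan, P. Neff,
Optimal incompatible Korn--Maxwell--Sobolev inequalities in all dimensions, arXiv:2206.10373.
\bibitem{GLV} F. Gmeineder, P. Lewintan, J. Van Schaftingen,
Limiting Korn--Maxwell--Sobolev inequalities for general incompatibilities, arXiv:2405.10349.
\bibitem{GS} F. Gmeineder, D. Spector,
On Korn--Maxwell--Sobolev inequalities, J. Math. Anal. Appl. 502 (2021).
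\bibitem{Gri} P. Grisvard, Elliptic Problems in Nonsmooth Domains, Pitman, 1985.
\bibitem{GSa} B. Gustafsson, M. Sakai,
Properties of some balayage operators, with applications to quadrature domains and moving boundary
problems, Nonlinear Anal. 22 (1994).
\bibitem{Iv} P. Ivanisvili,
Inequality for Burkholder's martingale transform, Anal. PDE 8 (2015).
\bibitem{KP} D. Kinderlehrer, P. Pedregal,
Characterizations of Young measures generated by gradients,
Arch. Ration. Mech. Anal. 115 (1991).
\bibitem{LMN} P. Lewintan, S. M\"uller, P. Neff,
Korn inequalities for incompatible tensor fields in three space dimensions with conformally
invariant dislocation energy, arXiv:2011.10573.
\bibitem{LN} P. Lewintan, P. Neff,
Ne\v cas--Lions lemma revisited: An $L^p$-version of the generalized Korn inequality for
incompatible tensor fields, arXiv:1912.08447.
\bibitem{LN2} P. Lewintan, P. Neff,
$L^p$-trace-free generalized Korn inequalities for incompatible tensor fields in three space
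dimensions, arXiv:2004.05981.
\bibitem{NPW} P. Neff, D. Pauly, K.-J. Witsch,
A canonical extension of Korn's first inequality to H(Curl) motivated by gradient plasticity with
plastic spin, arXiv:1106.4731.
\bibitem{NPW2} P. Neff, D. Pauly, K.-J. Witsch,
Poincar\'e meets Korn via Maxwell: Extending Korn's first inequality to incompatible tensor fields,
arXiv:1203.2744.
\bibitem{NPW3} P. Neff, D. Pauly, K.-J. Witsch,
On an extension of Korn's first inequality to incompatible tensor fields on domains of arbitrary
dimensions, arXiv:1302.2661.
\bibitem{OSS} Y. Ouyang, D. Spector, C. B. Stockdale,
A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform, preprint, 2026.
\bibitem{Sv} V. \v Sver\'ak,
Examples of rank-one convex functions, Proc. Roy. Soc. Edinburgh Sect. A 114 (1990).
\end{thebibliography}}

\end{document}
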